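\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PN}{\mathbb{P}_N}
\newcommand{\QN}{\mathbb{Q}_N}
\newcommand{\iS}{\int_{\mathbb{S}^2}}
\newcommand{\bn}{\bar{\nabla}}
\newcommand{\tn}{\tilde{\nabla}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sP}{\mathsf{P}}
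\newcommand{\fin}{f^{\mathrm{in}}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\osc}{osc}

\title{Kac to Landau from the large deviation perspective}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a large deviation principle, with matching upper and lower bounds on all paths, for Kac's particle system in the grazing collision regime. It covers all soft potentials $\gamma\in[-4,0)$, Coulomb included, and needs no relation between the number of particles and the grazing parameter. It also holds for the Kac--Landau diffusion with its singular coefficients. The dynamical part of the rate function is one half of the defect in the Energy Dissipation Inequality that describes the Landau equation as a gradient flow. This confirms a prediction of Feliachi and Bouchet. The main step is to show that smooth curves are dense in energy among all curves of finite rate.
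\end{abstract}

\maketitle

\section{Introduction}
In a plasma, velocities change through the accumulation of many small deflections. In the spatially homogeneous case their distribution obeys the Landau equation
\begin{equation}\label{eq:landau}
\partial_tf=Q_L(f,f):=\nabla\cdot\int_{\R^3}|z|^{2+\gamma}\,\Pi[z]\,(f_*\nabla f-f\nabla_*f_*)\,dv_*,\qquad z=v-v_*.
\end{equation}
Here $f_*=f(v_*)$, $\Pi[z]$ projects onto $z^\perp$, and $\gamma=-3$ is the Coulomb case. Equation \eqref{eq:landau} is the grazing collision limit of the Boltzmann equation, which is in turn the law of large numbers for Kac's particle system. In that system, pairs among $N$ velocities $V_1,\dots,V_N$ collide at random according to
\[
v'=\frac{v+v_*}{2}+\frac{|z|}{2}\sigma,\qquad v_*'=\frac{v+v_*}{2}-\frac{|z|}{2}\sigma,\qquad k=\frac z{|z|},\quad \cos\theta=k\cdot\sigma,\quad\sigma\in\mathbb S^2 .
\]
Its generator is
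\begin{equation}\label{eq:generator}
\cL_Nu=\frac1N\sum_{i<j}\iS (u'-u)\,B_N(|v_i-v_j|,\theta)\,d\sigma,
\end{equation}
where $u'$ is the value of $u$ after the collision of the pair $(i,j)$. We let $B_N$ concentrate at $\theta=0$ as $N\to\infty$, and we study the empirical measure $\mu^N_t=\frac1N\sum_i\delta_{V_i(t)}$.

Carrillo, Delgadino, Desvillettes and Wu \cite{CDDW} interpreted \eqref{eq:landau} as a gradient flow of the entropy $\cH[f]=\int f\log f$. In their formulation a solution is a curve with $\cJ(f)\le0$, where
\begin{equation}\label{eq:EDI}
\cJ(f)=\cH[f_T]-\cH[f_0]+\frac12\int_0^TD_L(f_t)\,dt+\frac12\int_0^T|\dot f|_L^2\,dt,
\end{equation}
$D_L$ is the entropy dissipation, and $|\dot f|_L$ is the speed in the Landau metric. Carrillo, Delgadino and Wu \cite{CDW} derived this Energy Dissipation Inequality from Erbar's analogue for the Boltzmann equation \cite{Erbar} by the grazing collision limit. An equation can have many gradient flow structures, so one would like to know whether this one belongs to the collision process itself. We show that it does. If the initial velocities are independent with density $\fin$, then for every curve $f$, in the sense of large deviations,
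\begin{equation}\label{eq:informal}
\mathbb P(\mu^N\approx f)\asymp\exp\Big(-N\Big[\cH[f_0|\fin]+\tfrac12\cJ(f)\Big]\Big),
\end{equation}
where $\cH[\cdot|\cdot]$ is the relative entropy.

\smallskip
\paragraph{\textbf{Previous Results on Kac's Model.-}}
Miot, Pulvirenti and Saffirio \cite{MPS} studied the diffusion that arises from \eqref{eq:generator} in the grazing limit at fixed $N$. The law of large numbers in the Coulomb case was proved by Feng and Wang \cite{FW1} and by Tabary \cite{Tabary}, following the regularity theorem of Guillen and Silvestre \cite{GS}. Feng and Wang \cite{FW2} have since obtained a rate in relative entropy. These results describe the typical trajectory.

Feliachi and Bouchet \cite{FB} predicted the probability of atypical trajectories by a formal grazing limit of the Boltzmann large deviation Hamiltonian. Duong, He and Wu \cite{DHW} study a fluctuating Landau equation as a first step towards the conjectured rate function. We know of no earlier large deviation principle for a Kac system with a Landau limit.

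For models with a Boltzmann limit, upper bounds go back to L\'eonard \cite{Leonard}. The lower bounds of \cite{BBBO,Hey,BBBC}, and of \cite{BGSS} for deterministic hard spheres, hold on restricted classes of paths. This is a real issue: Heydecker \cite{Hey} showed that the predicted rate function for Kac's process is wrong, because paths that gain energy have finite cost. For the Landau limit we find that the prediction is right on every path when $-4\le\gamma<0$, and that it fails for $\gamma=0$.

\smallskip
\paragraph{\textbf{Large deviations and the gradient flow structure.-}}
The link between rate functions of reversible systems and functionals like \eqref{eq:EDI} is a known principle \cite{DG,ADPZ,MPR,Fathi}. The usual obstacle is the lower bound. A change of measure gives it for smooth paths only, and one must then approximate an arbitrary path without increasing its cost; see Fehrman and Gess \cite{FG} for this problem in the case of nonlinear diffusions. Here the mobility $|z|^{2+\gamma}\Pi[z]ff_*$ is singular, degenerate and quadratic in $f$, and the paths have only two moments.

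We smooth a curve with a Gaussian whose width grows linearly in $|v|$. Duong and He \cite{DH} observed that the cross-product form of the Landau gradient commutes with Gaussians of constant width. They deduced the chain rule for kernels with $|z|^\gamma$ replaced by $(1+|z|^2)^{\gamma/2}$, and they point out that their method does not reach the singular kernel. For that kernel the chain rule was proved in \cite{CDDW} when $\gamma>-3$, under additional weighted $L^p$ bounds. We treat the singularity by using that the smoothed gradient vanishes to second order at $z=0$, which compensates for $|z|^\gamma$ exactly when $\gamma\ge-4$. The growing width, and an estimate on the energy flux that needs $\gamma<0$, place the whole smoothed curve under one density of finite energy. Its tails can then be frozen at negligible cost. We use no uniqueness or regularity theorem for \eqref{eq:landau}.

\smallskip
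\paragraph{\textbf{Plan of the paper.-}}
Section~\ref{sec:main} states the results and reduces the main theorem to four steps. Sections~\ref{sec:notation} and~\ref{sec:gf} collect estimates on single collisions and on curves of finite action. Section~\ref{sec:smooth} contains the smoothing estimates and identifies the rate function. Section~\ref{sec:density} proves the density theorem. The probabilistic upper and lower bounds are in Sections~\ref{sec:upper} and~\ref{sec:lower}. The appendices treat the Kac--Landau diffusion and the case $\gamma=0$.

\section{Main Result}\label{sec:main}
Fix $T>0$ and $\gamma\in[-4,0)$. We write $\alpha=|z|^\gamma$, $\jb v=(1+|v|^2)^{1/2}$ and $\jb{\mu,\varphi}=\int\varphi\,d\mu$. As in \cite{GS,DH} we use the three vector fields
\[
X=z\times(\nabla-\nabla_*)\quad\text{on }\R^6,\qquad X\cdot\xi=\sum_lX_l\xi_l .
\]
They are divergence free and annihilate functions of $|z|$. For $\varphi=\varphi(v)$ we set $X\varphi=z\times(\nabla\varphi(v)-\nabla\varphi(v_*))$. Then $\alpha|X\varphi|^2=|\tn\varphi|^2$, where $\tn$ is the Landau gradient of \cite{CDW}. A function on $\R^6$ is \emph{symmetric} if it is invariant under $v\leftrightarrow v_*$.

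Let $\mathscr P$ be the set of probability measures on $\R^3$. Its weak topology is metrized by $d(\mu,\nu)=\sum_l2^{-l}|\jb{\mu-\nu,\varphi_l}|$, where $(\varphi_l)\subset C_c^\infty$ is dense in the unit ball of $C_0$. Let $\sD$ be the Skorokhod space of paths $[0,T]\to\mathscr P$, and let $d_\infty$ be the uniform distance. At a continuous path $f$, the open $d_\infty$-balls $\mathcal B(f,r)$ form a base of neighbourhoods in $\sD$. Finally, $\sC$ is the set of continuous paths of densities with $\sup_t(\jb{f_t,|v|^2}+\cH[f_t])<\infty$.

\begin{definition}[Action, dissipation and H-solutions]\label{def:main}
For $f\in\sC$, let $\nu_f=\frac12\alpha ff_*\,dv\,dv_*\,dt$. Let $(\cdot,\cdot)_f$ and $\|\cdot\|_f$ be the scalar product and norm of $L^2(\nu_f;\R^3)$. For test functions $\varphi\in C_c^\infty([0,T]\times\R^3)$ put
\[
\ell_f(\varphi)=\jb{f_T,\varphi_T}-\jb{f_0,\varphi_0}-\int_0^T\jb{f_t,\partial_t\varphi_t}\,dt .
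\]
A \emph{velocity} of $f$ is a field $U\in L^2(\nu_f;\R^3)$ such that
\begin{equation}\label{eq:GCE}
\ell_f(\varphi)=(U,X\varphi)_f\quad\text{for all test functions }\varphi.
\end{equation}
The \emph{action} $\cA(f)\in[0,\infty]$ is the infimum of $\|U\|_f^2$ over all velocities.

If the distribution $X(ff_*)$ on $\{z\neq0\}$ has a density with respect to $ff_*$, we call this density $X\log f$ and set $D_L(f)=\frac12\iint\alpha ff_*|X\log f|^2$. Otherwise $D_L(f)=\infty$. An \emph{H-solution} of \eqref{eq:landau} is a curve $f\in\sC$ with $\int_0^TD_L(f_t)dt<\infty$ which has $-X\log f$ as a velocity.
\end{definition}

These are the usual objects. One has $D_L(f)=2\iint|\tn\sqrt{ff_*}|^2$, and $-(X\log f,X\varphi)_f$ is Villani's weak form \cite{Villani} of $\int_0^T\jb{Q_L(f,f),\varphi}dt$. Equation \eqref{eq:GCE} is the grazing continuity equation of \cite{CDDW,CDW}, and $\cA(f)$ is the integral $\int_0^T|\dot f|_L^2dt$ in \eqref{eq:EDI}. We always read $\cJ$ in this way, and we define
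\begin{equation}\label{eq:I}
I(f)=\cH[f_0|\fin]+\tfrac12\cJ(f)\quad\text{for }f\in\sC,\qquad I=+\infty\quad\text{on }\sD\setminus\sC .
\end{equation}
Let $\PN$ be the law of the process \eqref{eq:generator} under the following assumptions.
\begin{enumerate}[label=(\textbf{A\arabic*})]
\item\label{A1} The initial velocities are independent with density $\fin$, and for some $\Lambda\ge1$
\[
\Lambda^{-1}e^{-\Lambda|v|^2}\le\fin(v)\le\Lambda e^{-|v|^2/\Lambda}.
\]
\item\label{A2} The kernel is $B_N(r,\theta)\sin\theta=\alpha_N(r)\beta_N(\theta)$. Each $\alpha_N$ is bounded, $0\le\alpha_N(r)\le r^\gamma$, and $\alpha_N(r)\to r^\gamma$ locally uniformly on $(0,\infty)$. Each $\beta_N\ge0$ is integrable and supported in $[0,\pi/2]$, and
\[
\theta^2\beta_N(\theta)\,d\theta\rightharpoonup\frac8\pi\,\delta_0\quad\text{weakly on }[0,\pi/2].
\]
\end{enumerate}

\begin{remark}
The density $\fin$ need not be continuous, and no speed of convergence is imposed in \ref{A2}. Screened Coulomb collisions are covered by $\gamma=-3$, $\alpha_N(r)=\max(r,r_N)^{-3}$ and $\beta_N(\theta)=\frac{8}{\pi|\log\epsilon_N|}\theta^{-3}\one_{\epsilon_N\le\theta\le\pi/2}$, for arbitrary sequences $r_N,\epsilon_N\downarrow0$.
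\end{remark}

\begin{theorem}[Large deviations from Kac to Landau]\label{thm:LDP}
Let $\gamma\in[-4,0)$ and assume \ref{A1} and \ref{A2}. Then $I$ has compact sublevel sets. For every open set $O\subset\sD$ and every closed set $S\subset\sD$,
\[
\liminf_{N\to\infty}\frac1N\log\PN(\mu^N\in O)\ge-\inf_OI,\qquad
\limsup_{N\to\infty}\frac1N\log\PN(\mu^N\in S)\le-\inf_SI .
\]
Under \ref{A1}, the same bounds hold for the Kac--Landau diffusion
\begin{equation}\label{eq:SDE}
dV_i=-\frac4N\sum_{j\ne i}|z_{ij}|^\gamma z_{ij}\,dt+\sqrt{\frac2N}\sum_{j\neq i}|z_{ij}|^{1+\frac\gamma2}\,\Pi[z_{ij}]\,d\mathsf B_{ij},\qquad z_{ij}=V_i-V_j,
\end{equation}
where $(\mathsf B_{ij})_{i<j}$ are independent Brownian motions in $\R^3$ and $\mathsf B_{ji}=-\mathsf B_{ij}$.
\end{theorem}

The statement is false for $\gamma=0$; see Appendix~\ref{app:maxwell}. The lower bound rests on an approximation theorem.

\begin{definition}\label{def:regular}
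A pair $(g,m)$ is \emph{regular} if $g\in\sC$ is smooth and positive on $[0,T]\times\R^3$, the functions $g$, $\nabla\log g$ and $D^2\log g$ are bounded, $m\in C_c^\infty([0,T]\times\R^6;\R^3)$ is symmetric, and
\[
\partial_tg+\int_{\R^3}X\cdot m\,dv_*=0 .
\]
Then $U=m/(\alpha gg_*)$ is a velocity of $g$. We call it the velocity of the pair.
\end{definition}

\begin{theorem}[Density in energy]\label{thm:density}
Let $f\in\sC$ satisfy $\cA(f)+\int_0^TD_L(f_t)dt<\infty$. There are regular pairs $(g^n,m^n)$, with velocities $U^n$, such that
\begin{equation}\label{eq:conv}
d_\infty(g^n,f)\to0,\qquad \int\jb v^2|g^n_t-f_t|\to0\quad\text{and}\quad\cH[g^n_t]\to\cH[f_t]\quad\text{for }t\in\{0,T\},
\end{equation}
and
\[
\limsup_n\int_0^TD_L(g^n_t)\,dt\le\int_0^TD_L(f_t)\,dt,\qquad\limsup_n\|U^n\|_{g^n}^2\le\cA(f).
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:LDP}]
Let $\mathcal E_N=\jb{\mu^N_t,|v|^2}$, which does not depend on $t$, and let $\osc(\mu,\epsilon)=\sup_{|t-s|\le\epsilon}d(\mu_s,\mu_t)$. The later sections establish four facts.
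\begin{enumerate}
\item\label{step:tight} (Section~\ref{sec:tight}.) For every $\eta>0$,
\[
\lim_{E\to\infty}\limsup_N\frac1N\log\PN(\mathcal E_N>E)=\lim_{\epsilon\downarrow0}\limsup_N\frac1N\log\PN(\osc(\mu^N,\epsilon)>\eta)=-\infty .
\]
\item\label{step:upper} (Section~\ref{sec:local}.) For every continuous path $f$ and every $E>0$,
\[
\lim_{r\downarrow0}\limsup_N\frac1N\log\PN(\mu^N\in\mathcal B(f,r),\ \mathcal E_N\le E)\le-I(f).
\]
\item\label{step:lower} (Section~\ref{sec:lower}.) For every regular pair $(g,m)$ with velocity $U$ and every $r>0$,
\[
\liminf_N\frac1N\log\PN(\mu^N\in\mathcal B(g,r))\ge-\cH[g_0|\fin]-\frac{\cH[g_T]-\cH[g_0]}2-\frac14\int_0^TD_L(g_t)dt-\frac14\|U\|_g^2 .
\]
\item\label{step:density} (Section~\ref{sec:density}.) Theorem~\ref{thm:density} holds.
\end{enumerate}
Let $f\in O$ with $I(f)<\infty$, and take $g^n$ from Step~\ref{step:density}. Since $|\log\fin|\le C\jb v^2$, \eqref{eq:conv} gives $\cH[g_0^n|\fin]\to\cH[f_0|\fin]$. Apply Step~\ref{step:lower} to $g^n$ and let $n\to\infty$. This proves the lower bound.

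Next fix $L>0$. By Step~\ref{step:tight} there are $E$ and $\epsilon_l>0$ such that the sets
\[
\mathcal K_n=\Big\{\mu\in\sD:\ \sup_t\jb{\mu_t,|v|^2}\le E,\quad\osc(\mu,\epsilon_l)\le1/l\ \text{ for }l\le n\Big\}
\]
satisfy $\limsup_N\frac1N\log\PN(\mu^N\notin\mathcal K_n)\le-L$ for all $n$. They are closed for $d_\infty$. By the Arzel\`a--Ascoli argument, any sequence $\mu^{(n)}\in\mathcal K_n$ has a subsequence converging uniformly to a continuous path in the compact set $\mathcal K=\bigcap_n\mathcal K_n$.

Suppose $L<\inf_SI$. Cover $S\cap\mathcal K$ by finitely many balls for which the $\limsup$ in Step~\ref{step:upper} is at most $-L$. These balls cover $S\cap\mathcal K_n$ for large $n$. Hence $\limsup_N\frac1N\log\PN(\mu^N\in S)\le-L$, which proves the upper bound.

Finally, suppose $I(f^j)\le L-1$ for all $j$. By the lower bound, every ball around $f^j$ meets every $\mathcal K_n$, so $f^j\in\mathcal K$. A subsequence converges uniformly to some $f$, and the lower bound gives $\liminf_N\frac1N\log\PN(\mu^N\in\mathcal B(f,r))\ge1-L$ for all $r$. Step~\ref{step:upper} then yields $I(f)\le L-1$. So the sublevel sets are compact. The statement about \eqref{eq:SDE} is deduced in Appendix~\ref{app:diffusion}.
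\end{proof}

The next result, proved in Section~\ref{sec:chain}, puts the rate function in Hamiltonian form.

\begin{theorem}[Identification of the rate function]\label{thm:rate}
Let $f\in\sC$ satisfy $\int_0^TD_L(f_t)dt<\infty$. Every velocity $U$ of $f$ obeys the chain rule
\begin{equation}\label{eq:chain}
\cH[f_T]-\cH[f_0]=(U,X\log f)_f .
\end{equation}
Moreover,
\begin{equation}\label{eq:FB}
\frac12\cJ(f)=\sup_{\varphi}\Big\{\ell_f(\varphi)-\int_0^T\Big[\jb{Q_L(f,f),\varphi}+\frac12\iint|\tn\varphi|^2ff_*\Big]dt\Big\}.
\end{equation}
In particular $\cJ(f)\ge0$, with equality if and only if $f$ is an H-solution.
\end{theorem}

The square bracket in \eqref{eq:FB} is, in our units, the Hamiltonian predicted in \cite{FB}. The last sentence is the equivalence between H-solutions and gradient flows that \cite{CDW} expects for the Landau equation on the whole range of $\gamma$.

\begin{corollary}
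Let $\mathcal S$ be the set of H-solutions of \eqref{eq:landau} with $f_0=\fin$. For each system in Theorem~\ref{thm:LDP} and each $r>0$ there is $c>0$ such that, for all large $N$, the event $d_\infty(\mu^N,\mathcal S)\ge r$ has probability at most $e^{-cN}$.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:rate}, $\mathcal S=\{I=0\}$. The closure of $\{d_\infty(\cdot,\mathcal S)\ge r\}$ in $\sD$ does not meet $\mathcal S$. Since $I$ has compact sublevel sets, its infimum over this closure is positive.
\end{proof}

\section{Notations and formulation of the grazing collision limit}\label{sec:notation}
We write $a\lesssim b$ for $a\le Cb$, $\mathbb B_R$ for the ball of radius $R$ about $0$ in $\R^3$, and $M_s$ for the centred Gaussian density on $\R^3$ with covariance $s\,\mathrm{Id}$. The \emph{collision invariants} are the linear combinations of $1$, $v_1,v_2,v_3$ and $|v|^2$. They satisfy $X\varphi=0$. We set
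\[
p=\max(2+\gamma,0)<2,\qquad b_N=\beta_N/\sin\theta,\qquad\bn\varphi=\varphi'+\varphi_*'-\varphi-\varphi_* .
\]
Collisions with $z=0$ have no effect, so we take $B_N=0$ there.

Reversing a collision is the involution $(v,v_*,\sigma)\mapsto(v',v_*',k)$. It preserves the measure $B_N\,d\sigma\,dv\,dv_*$. Hence Lebesgue measure and the products $M_s^{\otimes N}$ are reversible for $\cL_N$. For a vector field $\xi$ on $\R^6$, with $\xi'=\xi(v',v_*')$, we define
\[
\omega=\frac\theta2\,\frac{k\times\sigma}{|k\times\sigma|},\qquad\xi^\sharp=\omega\cdot\frac{\xi+\xi'}2 .
\]
The quantities $\omega$, $\xi^\sharp$ and $\bn\varphi$ change sign under reversal.

\begin{lemma}\label{lem:taylor}
Let $\varphi$ be smooth with bounded first and second derivatives, and let $\xi\in C_c^\infty(\R^6;\R^3)$.
\begin{enumerate}[label=(\alph*)]
\item We have $\iS\theta^2b_N\,d\sigma\lesssim1$, $\iS\theta^3b_N\,d\sigma\to0$, and $\iS\omega\otimes\omega\,b_N\,d\sigma\to2\Pi[z]$ uniformly.
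\item We have $\bn\varphi=\omega\cdot X\varphi+O(\theta^2)$ locally uniformly, and
\begin{equation}\label{eq:growth}
\alpha|X\varphi|^2\lesssim\jb z^p,\qquad\alpha|\bn\varphi|^2\lesssim\theta^2\jb z^p .
\end{equation}
\item The function $\xi^\sharp=\omega\cdot\xi+O(\theta^2)$ vanishes for $(v,v_*)$ outside a ball, and $\iS\xi^\sharp b_N\,d\sigma\to X\cdot\xi$ uniformly on $\{z\ne0\}$.
\end{enumerate}
The same holds with $b_N\one_{\theta\le\theta_0}$ in place of $b_N$, for any $\theta_0>0$.
\end{lemma}
\begin{proof}
At fixed $\theta$, the vector $\omega$ runs uniformly over the circle of radius $\theta/2$ in $z^\perp$. The azimuthal integrals of $\omega$ and $\omega\otimes\omega$ are therefore $0$ and $\frac\pi4\theta^2\Pi[z]$. With \ref{A2} this gives (a).

Freeze $\omega$. The flow of $\omega\cdot X$ fixes $v+v_*$ and solves $\dot z=2\omega\times z$. At time $1$ it carries $(v,v_*)$ to $(v',v_*')$, and it preserves $|z|$ and $|v|^2+|v_*|^2$. We have $|X\varphi|\lesssim\min(|z|,|z|^2)$, and $\alpha\min(|z|^2,|z|^4)\le\jb z^p$ because $\gamma\ge-4$. Taylor's formula along the flow gives (b). It also gives
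\[
\xi^\sharp=\omega\cdot\xi+\frac12\sum_{i,l}\omega_i\omega_lX_l\xi_i+O(\theta^3).
\]
Since $k\cdot X=0$, we have $\sum_{i,l}\Pi_{il}X_l\xi_i=X\cdot\xi$, and (c) follows. The truncated kernels again satisfy \ref{A2}.
\end{proof}

We will twice use a fact from linear algebra. If $A$ is a $3\times3$ matrix with traceless part $A^\circ$, then
\begin{equation}\label{eq:algebra}
A^\circ\text{ is a fixed linear function of the vectors }\ e_i\times Ae_j+e_j\times Ae_i,\quad1\le i,j\le3 .
\end{equation}
Indeed, if these vectors vanish, then $e\times Ae=0$ for all $e$, so $A$ is a multiple of the identity.

\section{Gradient flow structure and curves of finite action}\label{sec:gf}
We start with affine representations of the kind used in \cite{CDW}.

\begin{lemma}\label{lem:affine}
For $f\in\sC$,
\[
\frac14\cA(f)=\sup_\varphi\big\{\ell_f(\varphi)-\|X\varphi\|_f^2\big\},\qquad
\frac14\int_0^TD_L(f_t)\,dt=\sup_\xi\Big\{-\int(X\cdot\xi+|\xi|^2)\,d\nu_f\Big\}.
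\]
Here $\varphi$ ranges over test functions and $\xi$ over symmetric fields in $C_c^\infty([0,T]\times\{z\ne0\};\R^3)$. If $\cA(f)<\infty$, the infimum defining it is attained by a velocity in the closure $\mathcal G_f$ of the fields $X\varphi$ in $L^2(\nu_f;\R^3)$.
\end{lemma}
\begin{proof}
The statements on $\cA$ are the Riesz representation theorem on $\mathcal G_f$. Symmetrizing $\xi$ leaves the linear term unchanged and does not increase $\|\xi\|_f$, so we may drop the symmetry constraint. The second supremum is then finite if and only if $-\int X\cdot\xi\,d\nu_f=(Y,\xi)_f$ for some $Y\in L^2(\nu_f;\R^3)$ and all $\xi$. In that case it equals $\frac14\|Y\|_f^2$. Since $X\alpha=0$, this identity says that $X(ff_*)=ff_*Y$ on $\{z\neq0\}$ for almost every $t$.
\end{proof}

The next lemma shows that energy cannot travel from or to infinity at finite cost.

\begin{lemma}[Conservation laws and tails]\label{lem:tails}
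Let $f\in\sC$ have a velocity $U$. Then \eqref{eq:GCE} holds on every subinterval of $[0,T]$, for all smooth $\varphi$ with $\nabla\varphi$, $D^2\varphi$ and $\jb v^{-1}\partial_t\varphi$ bounded. The curve conserves momentum and energy, and
\begin{equation}\label{eq:shells}
\sum_{j\ge0}E_j<\infty,\qquad\text{where }E_j=4^j\sup_{t\in[0,T]}\int_{2^j\le\jb v<2^{j+1}}f_t\,dv .
\end{equation}
\end{lemma}
\begin{proof}
We localize in time using the continuity of $f$. Multiplying $\varphi$ by a cut-off at scale $R\ge1$ keeps its first two derivatives uniformly bounded. So \eqref{eq:growth} and dominated convergence give the first claim, and $\varphi=v_i$ gives conservation of momentum.

Let $\chi$ be smooth on $[0,\infty)$, with $\chi'$ compactly supported and constant near $0$. Put $\varphi_R=R^2\chi(|v|^2/R^2)$. Since $z\times v=z\times v_*=v\times v_*$,
\[
X\varphi_R=2\big(\chi'(|v|^2/R^2)-\chi'(|v_*|^2/R^2)\big)\,z\times v .
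\]
We claim that
\begin{equation}\label{eq:flux}
\alpha|X\varphi_R|^2\lesssim R^\gamma|v|^2|v_*|^2 .
\end{equation}
Fix a small $c=c(\chi)>0$. The claim is clear for $|z|\ge cR$. If $|z|<cR$ and $X\varphi_R\ne0$, then $|v|$ and $|v_*|$ are both comparable to $R$, and $|X\varphi_R|\lesssim|z|^2$. The left side of \eqref{eq:flux} is then $\lesssim R^{4+\gamma}$, which proves the claim.

By Cauchy--Schwarz, $\sup_t|\jb{f_t-f_0,\varphi_R}|\lesssim R^{\gamma/2}$. Taking $\chi(s)=s$ near $0$ and $R\to\infty$ gives conservation of energy. Now take $\chi\ge0$ equal to $1$ on $[\frac12,4]$ and supported in $[\frac14,8]$. For $j\ge1$ we get $E_j\le\jb{f_0,\varphi_{2^j}}+C2^{j\gamma/2}$. This is summable because $\sum_j\varphi_{2^j}\lesssim|v|^2$ and $\gamma<0$.
\end{proof}

Fix a radial probability density $\vartheta\in C_c^\infty(\mathbb B_1)$. For smooth $\varphi$, let $\sP\varphi$ be the unique collision invariant such that $\psi=\varphi-\sP\varphi$ satisfies
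\[
\int\vartheta\psi=0,\qquad\int\vartheta\nabla\psi=0,\qquad\int\vartheta\,v\cdot\nabla\psi=0 .
\]
The adjoint $\sP^*u$ is a linear combination of five fixed functions in $C_c^\infty(\mathbb B_1)$, whose coefficients are the mass, momentum and energy of $u$. The following estimate adapts the method of Desvillettes \cite{Des}.

\begin{lemma}[Coercivity]\label{lem:coercive}
Let $u$ be a probability density of finite energy with $u\ge c>0$ on $\mathbb B_1$. For smooth $\varphi$, $\psi=\varphi-\sP\varphi$ and $1\le R\le\infty$,
\[
\int_{\mathbb B_R}u\jb v^\gamma\big(|\nabla\psi|^2+|v\times\nabla\psi|^2\big)\le C\iint_{\mathbb B_R\times\mathbb B_1}\min(\alpha,1)\,uu_*|X\varphi|^2 .
\]
The constant depends only on $c$ and on a bound for the energy of $u$.
\end{lemma}
\begin{proof}
Let $\varsigma=\int\vartheta v_1^2$, $Ae_j=\int\vartheta v_j\nabla\psi$ and $c_j=\int\vartheta v_j\,v\times\nabla\psi$. The matrix $A$ is traceless. Also $\int\vartheta\,v\times\nabla\psi=0$, since $\vartheta$ is radial. Expanding the cross product in $X\varphi=X\psi$ gives
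\[
\int\vartheta_*X\varphi\,dv_*=v\times\nabla\psi,\qquad
\int\vartheta_*v_{*j}X\varphi\,dv_*=-\varsigma\,e_j\times\nabla\psi-v\times Ae_j+c_j .
\]
The integral of the second identity against $\vartheta$ is $c_j$. Its integral against $\vartheta v_i$ is $-\varsigma(e_j\times Ae_i+e_i\times Ae_j)$. By \eqref{eq:algebra}, both $c_j$ and $A$ are controlled by the $L^2(\mathbb B_1\times\mathbb B_1)$ norm of $X\varphi$. Therefore
\[
|\nabla\psi|^2+|v\times\nabla\psi|^2\lesssim\int_{\mathbb B_1}|X\varphi(v,v_*)|^2dv_*+\jb v^2\iint_{\mathbb B_1\times\mathbb B_1}|X\varphi|^2 .
\]
Multiply by $u\jb v^\gamma$ and integrate, using $\jb v^\gamma\lesssim\min(\alpha,1)$ for $v_*\in\mathbb B_1$.
\end{proof}

Let $g^n,g\in\sC$ be positive and $C^1$ in $v$. We say that $g^n\to g$ \emph{tamely} if $d_\infty(g^n,g)\to0$, if $g^n_t\to g_t$ in $C^1_{loc}$ and in $L^1(\jb v^2dv)$ for every $t$, and if
\begin{equation}\label{eq:tame}
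\sup_{n,t}\Big(\|g^n_t\|_\infty+\int\jb v^2\Big(g^n_t+\frac{|\nabla g^n_t|^2}{g^n_t}\Big)\Big)<\infty .
\end{equation}

\begin{lemma}\label{lem:tame}
If $g^n\to g$ tamely, then $\cH[g^n_t]\to\cH[g_t]$ for all $t$, and $\int_0^TD_L(g^n_t)dt\to\int_0^TD_L(g_t)dt$.
\end{lemma}
\begin{proof}
The bounds on the supremum and on the energy make the tails of the entropy integrals uniformly small, so the entropies converge. For $u=g^n_t$, the integrand of $D_L(u)$ is at most
\begin{equation}\label{eq:majorant}
|z|^{2+\gamma}uu_*\big(|\nabla\log u|^2+|\nabla_*\log u_*|^2\big).
\end{equation}
On $\mathbb B_R\times\mathbb B_R$ we use dominated convergence, since $|z|^{2+\gamma}$ is locally integrable. Outside this set, with $R\ge2$, there are two cases. If $|z|\ge1$, then $|z|^{2+\gamma}\lesssim R^{p-2}\jb v^2\jb{v_*}^2$. If $|z|<1$, both velocities exceed $R-1$, and we bound the undifferentiated density by its supremum. By \eqref{eq:tame}, the integral of \eqref{eq:majorant} over the outer region is $O(R^{p-2})$. The same splitting bounds its integral over $\R^6$ uniformly in $n$ and $t$. We conclude by dominated convergence in $t$.
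\end{proof}

\section{Gaussian smoothing of curves}\label{sec:smooth}
For $0<\delta\le\frac1{100}$ and $0\le\tau\le\delta$, define
\[
\lambda(v)=(\delta^2+\tau^2|v|^2)^{1/2},\qquad W=v+\lambda Z,\qquad W_*=v_*+\lambda_*Z_*,\qquad K\varphi(v)=\E\varphi(W),
\]
where $Z,Z_*$ are independent standard Gaussian vectors. The function $\lambda$ is $\tau$-Lipschitz, and
\[
\kappa(v):=\tau\jb v/\lambda(v)\le1 .
\]
The operator $K$ maps collision invariants to collision invariants. For $f\in\sC$ we put
\[
f^{\delta,\tau}_t(y)=K^*f_t(y)=\int M_{\lambda(v)^2}(y-v)f_t(v)\,dv,\qquad f^\delta=f^{\delta,0}=M_{\delta^2}*f .
\]
For fixed $\delta$, these curves satisfy \eqref{eq:tame} uniformly in $\tau$. Indeed, by convexity their weighted Fisher information is at most $\delta^{-2}\int f_t\,\E[\jb W^2|Z|^2]\,dv$. They are also bounded below on $\mathbb B_1$, uniformly in $t$ and $\tau$, because half of the mass of $f_t$ lies in a fixed ball.

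\subsection{A pointwise commutation estimate}
Let $\mathsf Y,\mathsf Y_*$ be independent rotation invariant random vectors with all moments finite. If $\varphi$ is smooth and $\nabla\varphi$ has polynomial growth, then
\begin{equation}\label{eq:commute}
\E\,X\varphi(v+\mathsf Y,v_*+\mathsf Y_*)=z\times\big(\E\nabla\varphi(v+\mathsf Y)-\E\nabla\varphi(v_*+\mathsf Y_*)\big).
\end{equation}
The mixed terms vanish by independence. Also $\E[\mathsf Y\times\nabla\varphi(v+\mathsf Y)]=0$, because $y\times\nabla\varphi(v+y)$ has zero mean on each sphere $|y|=r$. The two vectors need not have the same law.

\begin{lemma}\label{lem:pointwise}
Let $\varphi$ be smooth with $\nabla\varphi$ of polynomial growth. Put
\[
\Gamma(v,v_*)=\E\big[(\alpha|X\varphi|^2)(W,W_*)\big],\qquad n(v)=\E\big[\jb W^\gamma|\nabla\varphi(W)|^2\big].
\]
There is $C$, independent of $\varphi,\delta,\tau$, such that
\begin{equation}\label{eq:pointwise}
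\sqrt\alpha\,|XK\varphi|\le\Big(1+C\min\Big(1,\frac{\lambda+\lambda_*}{|z|}\Big)\Big)\sqrt\Gamma+C\kappa\jb{v_*}\sqrt n+C\kappa_*\jb v\sqrt{n_*}.
\end{equation}
\end{lemma}
\begin{proof}
Write $\psi_y=M_{\lambda(y)^2}*\varphi$, with the width frozen at $y$. The heat equation gives
\begin{align}
\nabla K\varphi(y)&=\nabla\psi_y+\tau^2y\,\Delta\psi_y,\label{eq:DK}\\
D^2K\varphi(y)&=D^2\psi_y+\tau^2(y\otimes\nabla\Delta\psi_y+\nabla\Delta\psi_y\otimes y)+\tau^4y\otimes y\,\Delta^2\psi_y+\tau^2\Delta\psi_y\,\mathrm{Id},\label{eq:D2K}
\end{align}
where the right sides are evaluated at $y$.

\emph{Distant pairs: $|z|>\lambda+\lambda_*$.} By \eqref{eq:commute}, \eqref{eq:DK} and $z\times v=z\times v_*$,
\[
XK\varphi=\E\,X\varphi(W,W_*)+\tau^2(z\times v)\big(\Delta\psi_v(v)-\Delta\psi_{v_*}(v_*)\big).
\]
By Cauchy--Schwarz, the first term contributes at most $(\alpha\,\E|W-W_*|^{-\gamma})^{1/2}\sqrt\Gamma$. Since $\|W-W_*\|_{L^4}\le|z|+C(\lambda+\lambda_*)$ and $-\gamma\le4$, this is bounded by the first term of \eqref{eq:pointwise}.

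Gaussian integration by parts gives $\Delta\psi_v(v)=\lambda^{-1}\E[Z\cdot\nabla\varphi(W)]$. As $\jb W\lesssim\jb v(1+|Z|)$, we get $|\Delta\psi_v(v)|^2\lesssim\lambda^{-2}\jb v^{-\gamma}n$. By symmetry it remains to check that
\[
\tau^4\alpha\,|z\times v|^2\lambda^{-2}\jb v^{-\gamma}\lesssim\kappa^2\jb{v_*}^2 .
\]
If $|z|\ge\jb v/2$, this follows from $\alpha\lesssim\jb v^\gamma$ and $|z\times v|\le|v||v_*|$. If $\lambda<|z|<\jb v/2$, then $\jb{v_*}\ge\jb v/2$ and $\alpha|z|^2=|z|^{4+\gamma}|z|^{-2}\le\jb v^{4+\gamma}\lambda^{-2}$. The left side is then at most $\kappa^4\jb v^2$.

\emph{Close pairs: $|z|\le\lambda+\lambda_*$.} Since $z\times z=0$, only the traceless part of the Hessian enters $XK\varphi$:
\begin{equation}\label{eq:traceless}
|XK\varphi|\le|z|^2\sup_{y\in[v,v_*]}|(D^2K\varphi)^\circ(y)| .
\end{equation}
Fix $y\in[v,v_*]$ and write $\psi=\psi_y$. We have $|z|\le3\lambda$, so $\lambda_*$ and $\lambda(y)$ differ from $\lambda$ by at most $3\tau\lambda$. In \eqref{eq:D2K} the last term has no traceless part, $\tau^2|y|\le\lambda(y)$, and $\nabla\Delta\psi=\frac32\nabla\cdot(D^2\psi)^\circ$. Hence
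\[
|(D^2K\varphi)^\circ(y)|\lesssim\sum_{l=0}^2\lambda^l\,|\nabla^l(D^2\psi)^\circ(y)| .
\]
At any point $(x,x)$ of the diagonal,
\[
\partial_{v_i}\partial_{v_{*j}}X\psi=-e_i\times D^2\psi(x)e_j-e_j\times D^2\psi(x)e_i .
\]
So by \eqref{eq:algebra}, $\nabla^l(D^2\psi)^\circ(y)$ is a fixed linear function of the derivatives of order $l+2$ of $X\psi$ at $(y,y)$. By \eqref{eq:commute}, $X\psi$ is the convolution of $X\varphi$ with $M_{\lambda(y)^2}^{\otimes2}$, and we put the derivatives on this Gaussian. Its centre is within $C\lambda$ of $(v,v_*)$, and the ratios $\lambda/\lambda(y)$ and $\lambda_*/\lambda(y)$ lie in $[0.9,1.1]$. Since $0.9^2>\frac34$, changing variables to $(Z,Z_*)$ gives
\begin{align*}
|(D^2K\varphi)^\circ(y)|&\lesssim\lambda^{-2}\,\E\big[e^{(|Z|^2+|Z_*|^2)/8}\,|X\varphi(W,W_*)|\big]\\
&\le\lambda^{-2}\,\Big(\E\big[e^{(|Z|^2+|Z_*|^2)/4}|W-W_*|^{-\gamma}\big]\Big)^{1/2}\sqrt\Gamma\ \lesssim\ \lambda^{-2-\gamma/2}\sqrt\Gamma .
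\end{align*}
With \eqref{eq:traceless} we obtain $\sqrt\alpha|XK\varphi|\lesssim(|z|/\lambda)^{2+\gamma/2}\sqrt\Gamma\lesssim\sqrt\Gamma$, because $\gamma\ge-4$.
\end{proof}

\subsection{Action and dissipation of the smoothed curves}
\begin{proposition}\label{prop:action}
If $f\in\sC$ and $\cA(f)<\infty$, then $\cA(f^{\delta,\tau})<\infty$ and
\[
\limsup_{\delta\downarrow0}\limsup_{\tau\downarrow0}\cA(f^{\delta,\tau})\le\cA(f).
\]
\end{proposition}
\begin{proof}
Let $U$ be the optimal velocity of $f$, and write $h=f^{\delta,\tau}$. For a test function $\varphi$, put $\psi=\varphi-\sP\varphi$. The function $K\varphi$ is admissible in Lemma~\ref{lem:tails}, and $XK\sP\varphi=0$. Therefore
\[
\ell_h(\varphi)=\ell_f(K\varphi)=(U,XK\psi)_f .
\]
Apply Lemma~\ref{lem:pointwise} to $\psi$. By the definition of $h$, $\frac12\int_0^T\!\iint\Gamma ff_*=\|X\varphi\|_h^2$. By Lemma~\ref{lem:coercive},
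\[
\int_0^T\!\!\iint\jb{v_*}^2n\,ff_*\lesssim\int_0^T\!\!\int h\jb v^\gamma|\nabla\psi|^2\le C_\delta\|X\varphi\|_h^2,
\]
with $C_\delta$ independent of $\tau$. Cauchy--Schwarz and Lemma~\ref{lem:affine} now give
\[
\cA(h)^{1/2}\le\|U\|_f+C\Big\|\min\Big(1,\frac{\lambda+\lambda_*}{|z|}\Big)U\Big\|_f+C_\delta\|(\kappa+\kappa_*)U\|_f .
\]
As $\tau\downarrow0$ we have $\kappa\to0$ and $\lambda\to\delta$ pointwise. We conclude by dominated convergence, first in $\tau$ and then in $\delta$.
\end{proof}

\begin{proposition}\label{prop:diss}
If $f\in\sC$, then $\displaystyle\limsup_{\delta\downarrow0}\int_0^TD_L(f^\delta_t)\,dt\le\int_0^TD_L(f_t)\,dt$.
\end{proposition}
\begin{proof}
We may assume that the right side is finite. Fix a time with $D_L(f)<\infty$. Write $F=ff_*$, $Y=X\log f$, $\mathsf M=M_{\delta^2}^{\otimes2}$ and $F^\delta=\mathsf M*F=f^\delta f^\delta_*$. By Cauchy--Schwarz, $\jb z^{-2}F|Y|$ is integrable. Cut-offs depending on $|z|$ commute with $X$, so $XF=FY$ holds on all of $\R^6$. The fields $X_l$ generate rotations of $\R^6$, hence $XF^\delta=\mathsf M*(FY)$. For $|z|>\delta$ we use Jensen's inequality as in \cite{DH}:
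\[
|XF^\delta|^2/F^\delta\le\mathsf M*(F|Y|^2).
\]

Now let $x=(v,v_*)$ with $|z|\le\delta$. Put $\tilde x=(v_*,v)$ and $x_0=\frac12(x+\tilde x)$. The field $XF^\delta$ is symmetric and vanishes on the diagonal, so
\[
XF^\delta(x)=\int\Big[\frac{\mathsf M(x-y)+\mathsf M(\tilde x-y)}2-\mathsf M(x_0-y)\Big](FY)(y)\,dy .
\]
The bracket is a second difference, bounded in absolute value by $C(|z|/\delta)^2e^{C|x-y|/\delta}\mathsf M(x-y)$. Also $\alpha(|z|/\delta)^4\le\delta^\gamma$. Cauchy--Schwarz gives
\[
\alpha\frac{|XF^\delta|^2}{F^\delta}(x)\le C\delta^\gamma\int e^{C|x-y|/\delta}\,\mathsf M(x-y)\,(F|Y|^2)(y)\,dy .
\]
Integrating over both regions and using Fubini's theorem,
\[
D_L(f^\delta)\le\frac12\iint\varpi\Big(\frac{|z|}\delta\Big)\alpha F|Y|^2,\qquad
\varpi(r)=r^{-\gamma}\,\E\Big[|\zeta_r|^\gamma\one_{|\zeta_r|>1}+Ce^{C(|Z|+|Z_*|)}\one_{|\zeta_r|\le1}\Big],
\]
where $\zeta_r=re_1+Z-Z_*$. The event $|\zeta_r|<r/2$ has probability at most $Ce^{-cr^2}$. Hence $\varpi$ is bounded and tends to $1$ as $r\to\infty$. Dominated convergence finishes the proof.
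\end{proof}

\subsection{The chain rule}\label{sec:chain}
\begin{proof}[Proof of Theorem~\ref{thm:rate}]
Take $\tau=0$, so that $K$ is convolution with $M_{\delta^2}$. Lemma~\ref{lem:pointwise} gives
\begin{equation}\label{eq:Kbound}
\|XK\psi\|_f\le C\|X\psi\|_{f^\delta}.
\end{equation}
This applies to $\psi=\log(f^\delta+\eta)$ for $\eta\ge0$, since the logarithmic gradient of a Gaussian mixture grows at most linearly.

Let $U$ be a velocity. For each $y$, Lemma~\ref{lem:tails} shows that $t\mapsto f^\delta_t(y)$ is absolutely continuous, with derivative $\frac12\iint\alpha ff_*\,U\cdot X[M_{\delta^2}(\cdot-y)]$. We have $\int|X[M_{\delta^2}(\cdot-y)]|\,dy\le C_\delta\min(|z|,|z|^2)$. For $\eta>0$ we may therefore multiply by the bounded function $\log(f^\delta+\eta)$ and use Fubini's theorem:
\[
\Big[\int\big((f^\delta_t+\eta)\log(f_t^\delta+\eta)-\eta\log\eta\big)dy\Big]_{t=0}^{t=T}=\big(U,XK\log(f^\delta+\eta)\big)_f .
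\]
Let $\eta\downarrow0$. On the right we use \eqref{eq:Kbound} and dominated convergence, with the integrable majorant \eqref{eq:majorant} for $u=f^\delta$. We obtain
\begin{equation}\label{eq:chaindelta}
\cH[f^\delta_T]-\cH[f_0^\delta]=(U,Y_\delta)_f,\qquad Y_\delta=XK\log f^\delta=\E\,X\log f^\delta(W,W_*).
\end{equation}
By Jensen's inequality and lower semicontinuity, $\cH[f_t^\delta]\to\cH[f_t]$. By \eqref{eq:Kbound} and Proposition~\ref{prop:diss}, $\|Y_\delta\|_f$ stays bounded.

To identify the weak limit of $Y_\delta$, take $\xi\in C_c^\infty([0,T]\times\{z\ne0\};\R^3)$. Then
\[
(\xi/\alpha,Y_\delta)_f=\frac12\int_0^T\!\!\iint ff_*\,\E\big[\xi(v,v_*)\cdot X\log f^\delta(W,W_*)\big].
\]
We have $\E[|W-W_*|^{-\gamma}|\xi(W,W_*)-\xi(v,v_*)|^2]\lesssim\delta^2$ uniformly. By Cauchy--Schwarz, replacing $\xi(v,v_*)$ with $\xi(W,W_*)$ changes the integral by $O(\delta)$. After this replacement it equals $-\frac12\int_0^T\!\iint f^\delta f^\delta_*X\cdot\xi$, which tends to $(\xi/\alpha,X\log f)_f$. The fields $\xi/\alpha$ are dense in $L^2(\nu_f;\R^3)$. Thus $Y_\delta\rightharpoonup X\log f$, and \eqref{eq:chaindelta} gives \eqref{eq:chain}.

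The right side of \eqref{eq:FB} is $\sup_\varphi\{\ell_f(\varphi)+(X\log f,X\varphi)_f-\|X\varphi\|_f^2\}$. If $f$ has no velocity, both sides of \eqref{eq:FB} are infinite. Otherwise let $U\in\mathcal G_f$ be the optimal velocity. For $Y\perp\mathcal G_f$ the field $U+Y$ is also a velocity, so \eqref{eq:chain} gives $(Y,X\log f)_f=0$. Hence $X\log f\in\mathcal G_f$, and the supremum equals $\frac14\|U+X\log f\|_f^2$. By \eqref{eq:chain} this is $\frac12\cJ(f)$. The supremum vanishes exactly when $-X\log f$ is a velocity.
\end{proof}

\section{Density in energy of regular curves}\label{sec:density}
\begin{proof}[Proof of Theorem~\ref{thm:density}]
We make successive approximations. A diagonal argument combines them.

\emph{Step 1: smoothing.} As $\delta\downarrow0$, the curves $f^\delta$ converge to $f$ in the sense of \eqref{eq:conv}. For fixed $\delta$, $f^{\delta,\tau}\to f^\delta$ tamely as $\tau\downarrow0$. By Lemma~\ref{lem:tame} and Propositions~\ref{prop:action} and~\ref{prop:diss}, it suffices to approximate $h=f^{\delta,\tau}$ for fixed $0<\tau\le\delta$. From now on constants may depend on $f,\delta,\tau$. Let $U$ be the optimal velocity of $h$.

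\emph{Step 2: a majorant independent of time.} With the numbers $E_j$ of \eqref{eq:shells}, define the smooth positive probability density
\[
w(y)=c\sum_{j\ge0}E_j\,2^{-5j}\jb{2^{-j}y}^{-6}.
\]
Term by term we see that
\[
\int|y|^2w<\infty,\qquad w\lesssim\jb y^{-5},\qquad|\nabla w|+|D^2w|\lesssim w,
\]
and that $w$ varies by at most a factor $2^6$ on each annulus $\mathbb B_{2R}\setminus\mathbb B_R$.

If $2^j\le\jb v<2^{j+1}$, then $\lambda(v)$ is comparable to $2^j$, because $\tau>0$. So each $y$-derivative of $M_{\lambda(v)^2}(y-v)$ is $\lesssim2^{-3j}\jb{2^{-j}y}^{-6}$. Summing over the shells gives
\begin{equation}\label{eq:dominate}
|\nabla^lh_t|\le C_l\,w\qquad\text{for all }t\in[0,T],\ l\ge0 .
\end{equation}
We also have, for all $a\in\R^3$,
\[
\int\alpha\,w_*|z\times a|^2dv_*\lesssim\jb v^\gamma\big(|a|^2+|v\times a|^2\big).
\]
On $|z|\ge\jb v/2$ this follows from $|z\times a|\le|v\times a|+|v_*||a|$. On $|z|<\jb v/2$ it follows from $w_*\lesssim\jb v^{-5}$, since the integral of $|z|^{2+\gamma}$ there is $\lesssim\jb v^{5+\gamma}$. Together with \eqref{eq:dominate}, this shows that every test function $\phi$ satisfies
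\begin{equation}\label{eq:reverse}
\|X\phi\|_h^2\lesssim\int_0^T\!\!\int w\jb v^\gamma\big(|\nabla\phi|^2+|v\times\nabla\phi|^2\big).
\end{equation}

\emph{Step 3: freezing the tails.} Let $0\le\chi\le1$ be a radial cut-off, equal to $1$ on $\mathbb B_1$ and supported in $\mathbb B_2$. Let $\zeta$ be a probability density supported in $\mathbb B_2\setminus\mathbb B_1$. We take both to be squares of smooth functions, and set $\chi_R=\chi(\cdot/R)$ and $\zeta_R=R^{-3}\zeta(\cdot/R)$. Define
\[
a_t=\int(1-\chi_R)h_t,\qquad \varrho_t=\sP^*\big[(1-\chi_R)h_t-a_t\zeta_R\big],\qquad h^R_t=\chi_Rh_t+a_t\zeta_R+\varrho_t .
\]
For a test function $\varphi$, write $\psi=\varphi-\sP\varphi$ and $\phi=\chi_R(\psi-\jb{\zeta_R,\psi})$. A direct computation gives
\[
\jb{h^R_t,\varphi}=\big\langle h_t,\ \phi+\sP\varphi+\jb{\zeta_R,\psi}\big\rangle .
\]
Since $h$ conserves the collision invariants,
\begin{equation}\label{eq:ellR}
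\ell_{h^R}(\varphi)=\ell_h(\phi)=(U,X\phi)_h,\qquad\text{and}\qquad X\phi=X\varphi\ \text{ on }\mathbb B_R\times\mathbb B_R .
\end{equation}

By \eqref{eq:dominate}, $\sup_t\int_{|v|>R}|v|^2h_t\to0$ as $R\to\infty$. Hence $R^2a_t\to0$, and $\varrho_t\in C_c^\infty(\mathbb B_1)$ tends to $0$ in $C^1$, both uniformly in $t$. Note that $\varrho_t$ has mass zero. Let $\Omega_R=(\mathbb B_R\times\mathbb B_R)\cap\{\alpha\le R\}$. Given $\eta\in(0,1)$, choose $R\ge1/\eta$ so large that
\[
|\varrho_t|+|\nabla\varrho_t|\le\tfrac12\eta w\quad\text{for all }t,\qquad\|\one_{\Omega_R^c}U\|_h\le\eta^2,
\]
and put $g=(1-\eta)h^R+\eta w$. This is a curve of probability densities, and
\begin{equation}\label{eq:glower}
g\ge\tfrac12\eta w\ \text{ on }\R^3,\qquad g\ge(1-\eta)h\ \text{ on }\mathbb B_R,\qquad g=\eta w\ \text{ outside }\mathbb B_{2R}.
\end{equation}
It converges tamely to $h$ as $\eta\downarrow0$. For the bound \eqref{eq:tame}, write $g$ as the sum of the nonnegative functions $(1-\eta)\chi_Rh$, $(1-\eta)a_t\zeta_R$ and $\eta w+(1-\eta)\varrho_t$. Each has uniformly bounded weighted Fisher information, and this functional is subadditive.

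\emph{Step 4: a compactly supported flux.} Define
\[
[Y]^2=\frac12\int_0^T\!\!\iint_{\mathbb B_{2R}\times\mathbb B_{2R}}\min(\alpha,R)\,gg_*|Y|^2 .
\]
By \eqref{eq:glower}, $(1-\eta)\|\one_{\Omega_R}X\varphi\|_h\le[X\varphi]$. Next apply \eqref{eq:reverse} to $\phi$. We have $v\times\nabla\chi_R=0$. The term containing $\nabla\chi_R$ is controlled by Poincar\'e's inequality on $\mathbb B_{2R}\setminus\mathbb B_R$, where the weight $w\jb v^\gamma$ is comparable to a constant. Using Lemma~\ref{lem:coercive} with $u=w$, and then \eqref{eq:glower}, we get
\[
\|X\phi\|_h^2\lesssim\int_0^T\!\!\int_{\mathbb B_{2R}}w\jb v^\gamma\big(|\nabla\psi|^2+|v\times\nabla\psi|^2\big)\lesssim\eta^{-2}[X\varphi]^2,
\]
with constants independent of $R$ and $\eta$. Splitting \eqref{eq:ellR} over $\Omega_R$ and its complement yields
\[
|\ell_g(\varphi)|=(1-\eta)|(U,X\phi)_h|\le\big(\cA(h)^{1/2}+C\eta\big)[X\varphi].
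\]
By the Riesz theorem, $\ell_g$ is represented in the scalar product of $[\,\cdot\,]$ by a symmetric field $Y$ with $[Y]\le\cA(h)^{1/2}+C\eta$. Put $m=\one_{\mathbb B_{2R}\times\mathbb B_{2R}}\min(\alpha,R)gg_*Y$. Then $m\in L^2([0,T]\times\R^6)$ is symmetric with compact support, and
\begin{equation}\label{eq:m}
\ell_g(\varphi)=\frac12\int_0^T\!\!\iint m\cdot X\varphi,\qquad\frac12\int_0^T\!\!\iint\frac{|m|^2}{\alpha gg_*}\le\big(\cA(h)^{1/2}+C\eta\big)^2 .
\end{equation}

\emph{Step 5: a smooth flux.} Keep $\eta$ and $R$ fixed. With $\vartheta_r=r^{-3}\vartheta(\cdot/r)$, put
\[
m^r=\vartheta_r^{\otimes2}*m,\qquad g^r=g_0+\vartheta_r*(g-g_0).
\]
By \eqref{eq:commute}, the pair $(g^r,m^r)$ satisfies the identity in \eqref{eq:m}. That is, $g^r_t=g_0-\int_0^t\!\int X\cdot m^r\,dv_*\,ds$. The functions $g_t-g_0$ are supported in a fixed ball, and each of their $v$-derivatives is bounded uniformly in $t$. Hence $g^r_t\to g_t$ in $C^2(\R^3)$, uniformly in $t$.

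Extend $m^r$ by zero in time and mollify it in $t$ to obtain $\tilde m$. Define $\tilde g_t=g_0-\int_0^t\!\int X\cdot\tilde m\,dv_*\,ds$. Let the time scale and then $r$ tend to $0$. Then $\tilde m\to m$ in $L^2$ and $\tilde g_t-g_t\to0$ in $C^2$ uniformly in $t$, with all supports in fixed balls. On those balls $g$ is bounded below and $1/\alpha$ is bounded. So $(\tilde g,\tilde m)$ is eventually a regular pair, $\tilde g\to g$ tamely, and the second integral in \eqref{eq:m} passes to the limit. Lemma~\ref{lem:tame} completes the proof.
\end{proof}

\section{Compactness and the upper bound}\label{sec:upper}
When $\gamma<-2$, the drift of $\jb{\mu^N,\varphi}$ is not bounded uniformly in $N$. Both arguments in this section use reversibility to avoid estimating it.

\subsection{Compactness of curves}\label{sec:tight}
We prove Step~\ref{step:tight}. The bound on $\mathcal E_N$ follows from \ref{A1} and the exponential Chebyshev inequality. Since $\fin\le CM_{\Lambda/2}$, it suffices to bound the oscillation for the process started from $M_{\Lambda/2}^{\otimes N}$ and conditioned on $\mathcal E_N\le E$, for each $E$. This process is stationary and reversible.

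For $\varphi\in C_c^\infty(\R^3)$, let $\Sigma=\sum_i\varphi(v_i)$ and $\mathcal M_t=\Sigma_t-\Sigma_0-\int_0^t(\cL_N\Sigma)_s\,ds$. This martingale has jumps of size at most $4\|\varphi\|_\infty$. By \eqref{eq:growth}, its predictable bracket grows at a rate at most $CN(1+E)$. So for each $a>0$ there is $C_a$, independent of $N$, such that $\exp(\pm a\mathcal M_t-C_aNt)$ are supermartingales. Cover $[0,T]$ by overlapping intervals of length $2\epsilon$ and use the maximal inequality on each. This gives
\[
\mathbb P\Big(\sup_{|t-s|\le\epsilon}|\mathcal M_t-\mathcal M_s|>N\eta\Big)\le2\Big(1+\frac T\epsilon\Big)e^{-N(a\eta/2-2C_a\epsilon)} .
\]
The martingale $\hat{\mathcal M}$ of the time-reversed process obeys the same bound. We use the decomposition of Lyons and Zheng \cite{LZ}:
\begin{equation}\label{eq:LZ}
2(\Sigma_t-\Sigma_s)=(\mathcal M_t-\mathcal M_s)-(\hat{\mathcal M}_{T-s}-\hat{\mathcal M}_{T-t}).
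\end{equation}
Letting $N\to\infty$, then $\epsilon\downarrow0$, then $a\to\infty$ gives the required estimate for the oscillation of $\jb{\mu^N,\varphi}$. For a given $\eta$, only finitely many of the functions $\varphi_l$ defining $d$ matter. This proves Step~\ref{step:tight}.

\subsection{The local upper bound}\label{sec:local}
Let $\varphi,\xi$ be as in Lemma~\ref{lem:affine}. Let $\psi_0$ and $\psi_T+\jb v$ be bounded and continuous on $\R^3$. Define the symmetric function
\[
\Theta_N(t,v,v_*)=\iS\big(\cosh\bn\varphi+e^{\xi^\sharp}-2\big)B_N\,d\sigma
\]
and the functional
\[
\Psi_N(\mu)=\jb{\mu_0,\psi_0}+\jb{\mu_T,\psi_T}+\ell_\mu(\varphi)-\frac12\int_0^T\!\!\iint\Theta_N\,d\mu_t\,d\mu_t\,dt .
\]
The next lemma combines the exponential weights of Davies, in the form used for jump processes in \cite{CKS}, with the Donsker--Varadhan bound for a Dirichlet form.

\begin{lemma}\label{lem:FK}
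We have $\E\,e^{N\Psi_N(\mu^N)}\le\big(\|\fin e^{\psi_0}\|_{L^2}\|e^{\psi_T}\|_{L^2}\big)^N$.
\end{lemma}
\begin{proof}
The quantity $N\ell_{\mu^N}(\varphi)$ is the sum of $\bn\varphi$ over all collisions. By the Feynman--Kac formula, the expectation equals $\int(\fin e^{\psi_0})^{\otimes N}u_0$, where $u\ge0$ solves
\[
-\partial_tu=\frac1N\sum_{i<j}\Big[\iS\big(e^{\bn\varphi}u'-u\big)B_N\,d\sigma-\Theta_N(t,v_i,v_j)\,u\Big],\qquad u_T=(e^{\psi_T})^{\otimes N}.
\]
For fixed $N$ the operator on the right is bounded on $L^2(\R^{3N})$ and on $L^\infty$. We have $2uu'\le u^2+u'^2$ and $2uu'\le e^{\xi^\sharp}u^2+e^{-\xi^\sharp}u'^2$. Reversing collisions, we find for each pair
\[
\int\!\!\iS u\big(e^{\bn\varphi}u'-u\big)B_N=\int\!\!\iS\big[(\cosh\bn\varphi-1)uu'+uu'-u^2\big]B_N\le\int\Theta_Nu^2 .
\]
Hence $\|u_0\|_{L^2}\le\|u_T\|_{L^2}$, and Cauchy--Schwarz gives the claim.
\end{proof}

We now prove Step~\ref{step:upper}. Denote its left side by $-J$, and assume $J<\infty$. Then $\jb{f_t,|v|^2}\le E$ for all $t$. The variational formula for the entropy gives
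\begin{equation}\label{eq:DV}
\begin{split}
\sup_{\psi_T}\big\{\jb{f_t,\psi_T}-\log\|e^{\psi_T}\|_{L^2}\big\}&=\tfrac12\cH[f_t],\\
\sup_{\psi_0}\big\{\jb{f_0,\psi_0}-\log\|\fin e^{\psi_0}\|_{L^2}\big\}&=\tfrac12\cH[f_0]-\jb{f_0,\log\fin}.
\end{split}
\end{equation}
The map $\mu\mapsto\jb{\mu,\psi_T}$ is continuous on measures of energy at most $E$. Apply Lemma~\ref{lem:FK} on $[0,t]$ with $\varphi,\xi,\psi_0$ equal to zero. Chebyshev's inequality and \eqref{eq:DV} give $\frac12\cH[f_t]\le J+\log\|\fin\|_{L^2}$. Thus $f\in\sC$.

For general $\varphi,\xi$, Lemma~\ref{lem:taylor} shows that $|\Theta_N|\lesssim\jb z^p$ and
\[
\Theta_N\to\alpha\big(|X\varphi|^2+X\cdot\xi+|\Pi[z]\xi|^2\big)\quad\text{locally uniformly on }[0,T]\times\{z\ne0\}.
\]
Recall that $p<2$ and that $f_t\otimes f_t$ does not charge the diagonal. Hence $\Psi_N(\mu)$ converges when $N\to\infty$ and $\mu\to f$ uniformly among paths of energy at most $E$. Chebyshev's inequality, Lemma~\ref{lem:FK} and $|\Pi\xi|\le|\xi|$ give
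\begin{align*}
J\ge{}&\big\{\jb{f_0,\psi_0}-\log\|\fin e^{\psi_0}\|_{L^2}\big\}+\big\{\jb{f_T,\psi_T}-\log\|e^{\psi_T}\|_{L^2}\big\}\\
&+\big\{\ell_f(\varphi)-\|X\varphi\|_f^2\big\}-\int(X\cdot\xi+|\xi|^2)\,d\nu_f .
\end{align*}
The four terms can be optimized independently. By \eqref{eq:DV} and Lemma~\ref{lem:affine},
\[
J\ge-\jb{f_0,\log\fin}+\frac12\cH[f_0]+\frac12\cH[f_T]+\frac14\cA(f)+\frac14\int_0^TD_L(f_t)\,dt=I(f).
\]

\section{The lower bound at regular curves}\label{sec:lower}
We prove Step~\ref{step:lower} by the classical change of measure \cite{KL}. Let $(g,m)$ be regular with velocity $U$, and write $G=gg_*$. We multiply the collision rates by
\[
q=\frac{2G'}{G+G'}+\one_{\theta\le\theta_0}\frac{m^\sharp}{2\alpha G}.
\]
The first term is Barker's acceptance rule, which is reversible for $g_t^{\otimes N}$. The second term creates the flux $m$. It is $O(\theta)$ and vanishes outside a ball, on which the first term is bounded below. We fix $\theta_0>0$ so small that the second term is smaller than the first in absolute value. If $q'$ denotes the factor of the reversed collision, then $q$ and $\hat q=G'q'/G$ are positive and bounded, and
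\[
q-\hat q=\one_{\theta\le\theta_0}\frac{m^\sharp}{\alpha G}.
\]
Let $\QN$ be the law of the process with kernel $qB_N$ and initial density $g_0^{\otimes N}$. Let $\cL_N^q$ be its generator and $\rho^N_t$ its density at time $t$. This density is symmetric in the particles.

We show that $\rho^N_t$ stays close to $g_t^{\otimes N}$ by the relative entropy method of Yau \cite{Yau}, in the mean-field form of Jabin and Wang \cite{JW}. We use the exponential inequality for degenerate $U$-statistics \cite[Proposition 2.3]{AG}. It provides universal constants $c,C>0$ with the following property. If $u$ is a probability density, and $\Phi$ is symmetric with $|\Phi|\le1$ and $\int\Phi(v,v_*)u_*\,dv_*=0$ for all $v$, then
\begin{equation}\label{eq:Ustat}
\int\exp\Big(\frac cN\Big|\sum_{i<j}\Phi(v_i,v_j)\Big|\Big)u^{\otimes N}\le C\quad\text{for all }N.
\end{equation}

\begin{lemma}\label{lem:chaos}
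We have $\sup_{t\le T}\cH[\rho^N_t|g_t^{\otimes N}]=o(N)$.
\end{lemma}
\begin{proof}
Put
\[
\Phi_N=\iS(q-\hat q)B_N\,d\sigma=\frac{\alpha_N}{\alpha G}\int_{\theta\le\theta_0}m^\sharp b_N\,d\sigma,\qquad
\mathcal R_N=\sum_i\partial_t\log g(v_i)+\frac1N\sum_{i<j}\Phi_N(v_i,v_j).
\]
The ratio $u=\rho^N/g^{\otimes N}$ solves
\[
\partial_tu=\frac1N\sum_{i<j}\iS\hat q\,(u'-u)B_N\,d\sigma-\mathcal R_Nu,\qquad u_0=1 .
\]
For fixed $N$ it is therefore bounded above and below by positive constants, and we may differentiate the entropy. Using $u\,\cL^q_N\log u\le\cL_N^qu$, then reversal of collisions and conservation of mass, we get
\begin{equation}\label{eq:yau}
\frac d{dt}\int\rho^N\log u\le\int g^{\otimes N}(\cL^q_Nu+\partial_tu)=-\int\rho^N\mathcal R_N .
\end{equation}

By Lemma~\ref{lem:taylor}(c), the functions $\Phi_N$ are uniformly bounded and supported in a fixed ball. They converge to $X\cdot m/G$ locally uniformly off the diagonal. Hence, uniformly in $(t,v)$,
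\[
\phi_N(v):=\int\Phi_Ng_*\,dv_*\longrightarrow\frac1g\int X\cdot m\,dv_*=-\partial_t\log g .
\]
Also $\iint\Phi_NG=0$, because $m^\sharp$ is odd under reversal. So $\Phi_N^0=\Phi_N-\phi_N(v)-\phi_N(v_*)$ is symmetric, uniformly bounded, and satisfies $\int\Phi_N^0g_*\,dv_*=0$. Moreover, uniformly,
\[
\mathcal R_N=\frac1N\sum_{i<j}\Phi^0_N(v_i,v_j)+o(N).
\]
The entropy inequality and \eqref{eq:Ustat} bound the right side of \eqref{eq:yau} by $C\cH[\rho^N_t|g_t^{\otimes N}]+C+o(N)$. Gr\"onwall's lemma gives the result.
\end{proof}

By superadditivity of the relative entropy and Pinsker's inequality, the law of $(V_1(t),V_2(t))$ under $\QN$ converges to $G_t$ in total variation. In particular $\mu^N_t\to g_t$ in probability for each $t$.

We next compute the cost. Girsanov's formula for jump processes gives
\[
\frac1N\cH[\QN|\PN]=\cH[g_0|\fin]+\frac{N-1}{2N}\int_0^T\E_{\QN}c_N(t,V_1(t),V_2(t))\,dt,
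\]
where $c_N=\iS(q\log q-q+1)B_N\,d\sigma$. We have $q\log q-q+1\le(q-1)^2$ and
\[
q-1=\tanh\big(\tfrac12\bn\log g\big)+\one_{\theta\le\theta_0}\frac{m^\sharp}{2\alpha G}=\frac12\,\omega\cdot(X\log g+U)+O(\theta^2),
\]
with a locally uniform remainder. By Lemma~\ref{lem:taylor}, $c_N\lesssim\jb z^p$ and $c_N\to\frac\alpha4|\Pi[z](X\log g+U)|^2$ for $z\neq0$. Conservation of energy gives $\E_{\QN}|V_1(t)|^2=\jb{g_0,|v|^2}$. Since $p<2$, we may pass to the limit:
\begin{equation}\label{eq:cost}
\limsup_N\frac1N\cH[\QN|\PN]\le\cH[g_0|\fin]+\frac14\|X\log g+U\|_g^2 .
\end{equation}

For every event $A$ we have
\begin{equation}\label{eq:entropyineq}
\QN(A)\log\frac1{\PN(A)}\le\cH[\QN|\PN]+\log2 .
\end{equation}
Together with Step~\ref{step:tight} and \eqref{eq:cost}, this gives $\lim_{\epsilon\downarrow0}\limsup_N\QN(\osc(\mu^N,\epsilon)>\eta)=0$ for all $\eta>0$. The convergence at fixed times therefore improves to $\QN(\mu^N\in\mathcal B(g,r))\to1$. Applying \eqref{eq:entropyineq} to this event,
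\[
\liminf_N\frac1N\log\PN(\mu^N\in\mathcal B(g,r))\ge-\cH[g_0|\fin]-\frac14\|X\log g+U\|_g^2 .
\]
Finally, $(X\log g,U)_g=\int_0^T\!\int\partial_tg\,\log g=\cH[g_T]-\cH[g_0]$. Expanding the square proves Step~\ref{step:lower}.

\appendix
\section{The Kac--Landau diffusion}\label{app:diffusion}
We prove the last statement of Theorem~\ref{thm:LDP}. The generator of \eqref{eq:SDE} is $\frac1N\sum_{i<j}\alpha(|z_{ij}|)\sum_l(X^{ij}_l)^2$, where $X^{ij}$ acts on the pair $(v_i,v_j)$. For $r>0$, replace $\alpha$ by a smooth bounded positive function $\alpha^r\le\alpha$ of $|z|$, equal to $\alpha$ for $|z|\ge r$. The regularized system has locally Lipschitz coefficients and conserves energy. It is thus globally well posed, and $M_{\Lambda/2}^{\otimes N}$ is reversible for it. It agrees with \eqref{eq:SDE} until the first time $T_r$ at which two velocities are within distance $r$.

Let $\Sigma=\chi((v_1-v_2)/r)$, with $\chi$ the radial cut-off of Section~\ref{sec:density}. Then $X^{12}\Sigma=0$. For the stationary regularized process, \eqref{eq:LZ} and Doob's inequality give, for $r\le1$,
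\[
\E\sup_{t\le T}\Sigma_t^2\le C_N\int\one_{|v_1-v_2|\le2r}\big(1+r^{-2}|v_1-v_3|^{2+\gamma}\big)M_{\Lambda/2}^{\otimes3}\le C_Nr .
\]
By \ref{A1} and a union bound over pairs, $\mathbb P(T_r\le T)\le C_Nr$ also for the initial law $(\fin)^{\otimes N}$, with a larger $C_N$. So two velocities almost surely never meet, and \eqref{eq:SDE} has a unique global solution. Choose $r_N\le1/N$ with $C_Nr_N\le e^{-N^2}$, and put $\alpha_N=\alpha^{r_N}$.

Fix $N$. Take integrable $\beta\ge0$ with $\int\theta^2\beta=8/\pi$, and let its support shrink to $\{0\}$. By the Taylor expansion in the proof of Lemma~\ref{lem:taylor}, the generators \eqref{eq:generator} with kernel $\alpha_N\beta/\sin\theta$ converge, uniformly on each function in $C_c^\infty(\R^{3N})$, to the generator of the regularized diffusion. The limiting martingale problem is well posed and energy is conserved. Hence the processes converge in law in the Skorokhod topology \cite[Chapter 4, Section 8]{EK}.

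We can therefore choose $\beta_N$ supported in $[0,1/N]$ such that the laws on $\sD$ of the two empirical measures are at Prokhorov distance less than $e^{-N^2}$. The sequence $(\alpha_N,\beta_N)$ satisfies \ref{A2}. Its empirical measures are exponentially equivalent to those of \eqref{eq:SDE}. A large deviation principle whose rate function has compact sublevel sets passes to exponentially equivalent sequences \cite[Theorem 4.2.13]{DZ}. This completes the proof.

\section{Failure for Maxwellian molecules}\label{app:maxwell}
The following example hides energy in a few fast particles, as in \cite{Hey,BBBC}.

\begin{proposition}
Let $\gamma=0$ and $\fin=M_1$. The empirical measure of \eqref{eq:SDE} does not satisfy a large deviation principle with rate function \eqref{eq:I}.
\end{proposition}
\begin{proof}
Let $\PN$ now be the law of \eqref{eq:SDE}. Let $\QN$ be the law of the same diffusion with $\fin$ replaced by $(1-\eta)M_1+\eta M_{1/\eta}$, where $\eta=N^{-1/2}$. Then $d\QN/d\PN\le e^{N\mathcal E_N/2}$. By Chebyshev's inequality, under $\QN$ the empirical momentum $u_N$ tends to $0$ and $\mathcal E_N\to6$ in probability.

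Put $a(z)=|z|^2\Pi[z]$. For $\varphi\in C_c^\infty(\R^3)$, the martingale part of $\jb{\mu^N_t,\varphi}$ tends to $0$, and its drift is
\[
\big\langle\mu^N_t,\ (a(v-u_N)+A^N_t):D^2\varphi-4(v-u_N)\cdot\nabla\varphi\big\rangle,\qquad A^N_t=\jb{\mu^N_t,a(\cdot-u_N)}.
\]
The matrices $A_t^N$ are nonnegative with trace $2(\mathcal E_N-|u_N|^2)\to12$. So the laws of $\mu^N$ are tight. Pass to a subsequence along which $(\mu^N,A^N)$ converges in law, with the weak-$*$ topology of $L^\infty(0,T)$ for $A^N$. Almost every limit path $f$ is continuous, has bounded energy, starts from $M_1$, and solves
\[
\frac d{dt}\jb{f_t,\varphi}=\jb{f_t,(a+A_t):D^2\varphi-4v\cdot\nabla\varphi},\qquad A_t\ge0,\quad\operatorname{tr}A_t=12 .
\]
Take the truncations $\varphi_R$ of $|v|^2$ from Lemma~\ref{lem:tails} and let $R\to\infty$. The energy $e(t)$ of $f$ solves $e'=24-4e$ with $e(0)=3$, so it is not constant. On the other hand, \eqref{eq:flux} holds for $\gamma=0$, and $X\varphi_R\to0$ pointwise. By dominated convergence, curves of finite action still conserve energy. Hence $I(f)=\infty$.

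Choose such an $f$ in the support of the limit law. On $\{\mathcal E_N\le8\}$ we have $\PN\ge e^{-4N}\QN$. Thus $\limsup_N\frac1N\log\PN(\mu^N\in\mathcal B(f,r))\ge-4$ for every $r>0$. An upper bound with a lower semicontinuous rate function $I$ would force $I(f)\le4$, a contradiction.
\end{proof}

\end{document}
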